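# Unitary braided module categories over quantum groups come from symmetric pairs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a compact, simply connected semisimple Lie group and let $q>0$, $q\neq1$. We classify the ribbon twist-braided module C\*-categories over $\mathrm{Rep}_q\,G$: every connected one comes from the 2-cyclotomic Knizhnik–Zamolodchikov (KZ) equations of a symmetric pair. We deduce the equivalence of the KZ, Letzter–Kolb and Vogan quantizations of symmetric pairs, in all types and at every such $q$. De Commer, Neshveyev, Tuset and Yamashita conjectured this equivalence. It was known in rank one and, for the first two quantizations, over formal power series.

## 1. Introduction

Let $\mathcal C=\mathrm{Rep}_q\,G$ be the category of finite-dimensional admissible \*-representations of $U_q(\mathfrak g)$. By theorems of Drinfeld and Kazhdan–Lusztig, $\mathcal C$ is equivalent to the Drinfeld category defined by the KZ equations, and the equivalence can be chosen unitary [NT1].

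De Commer, Neshveyev, Tuset and Yamashita [DNTY1] attached three ribbon twist-braided module C\*-categories over $\mathcal C$ to an involution of $G$. They are built from the cyclotomic KZ equations, from the Letzter–Kolb coideal, and from a Vogan form of the involution. They conjectured that the three are equivalent.

**Previous results.** The best results I know are these.

- [DNTY1] proves the conjecture in rank one.
- [DNTY2] proves the KZ–coideal equivalence when $q=e^h$ with $h$ formal. Its introduction lists the case of real $q$ and the comparison with the Vogan picture as open.
- [DM] shows, as a step towards the conjecture, that the K-matrix generates the quantum symmetric space, except possibly in types EIII, EIV, EVI, EVII and EIX.
- [DC] develops highest weight theory for twisted reflection equation algebras and classifies the unitary highest weight modules in low rank. Untwisted type A is classified in [DCM].

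**New results.** Let $P\supset Q$ be the weight and root lattices, and $T=\mathrm{Hom}(P,U(1))$ the maximal torus. For a diagram automorphism $\tau$ with $\tau^2=1$, let $\Lambda=P^\tau$, let $W$ be the $\tau$-fixed subgroup of the Weyl group, and put
$$T_\tau=\{t\in T: t(\alpha+\tau\alpha)=1\text{ for all }\alpha\in Q\}.$$
For $t\in T_\tau$, the automorphism $\sigma_t=\mathrm{Ad}(t)\tau$ has square $1$. Let $\mathfrak k_t$ be its fixed compact Lie algebra, $\rho_t$ the half-sum of the positive roots of $\mathfrak k_t$, and $X_\lambda$ its irreducible unitary representation of highest weight $\lambda$.

We write $\mathrm{KZ}(t)$ for the KZ module category (§7) and $\mathcal V(t)$ for the Vogan category (§4). For a simple object $m$ of a module category $\mathcal M$, the *pointed category* $(\mathcal M,m)$ consists of the summands of the objects $m\odot V$, with $m$ marked. Equivalences are unitary and preserve the module structure, the braid and the marked object.

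**Theorem A.** Let $\tau$ be any diagram automorphism, $\mathcal M$ a ribbon $\tau$-braided module C\*-category over $\mathcal C$, and $m$ a simple object. Then $\tau^2=1$, and
$$(\mathcal M,m)\simeq(\mathrm{KZ}(t),X_\lambda)$$
for some $t\in T_\tau$ and some $\lambda$. The $W$-orbit of $(t|_\Lambda,\lambda+\rho_t)$ is a complete invariant of $(\mathcal M,m)$. All morphisms $m\odot U\to m\odot V$ are generated by the braid and the morphisms of $\mathcal C$.

**Theorem B.** For $t\in T_\tau$, the unitary highest weight module $L(t,\xi)$ exists if and only if $\xi-\rho_t$ is a dominant integral weight of $\mathfrak k_t$. There is an equivalence $\mathrm{KZ}(t)\simeq\mathcal V(t)$ sending $X_\lambda$ to $L(t,\lambda+\rho_t)$.

**Theorem C.** Let $\mathcal B$ be the parameter-free Letzter–Kolb \*-coideal of an involution $\theta$, with counit $\chi_0$.

1. We have $(\mathrm{Rep}\,\mathcal B,\chi_0)\simeq(\mathrm{KZ}(t),X)$, where $\sigma_t$ is $G$-conjugate to $\theta$ and $\dim X=1$. The equivalence preserves dimensions.
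2. Suppose $G$ is simple and $\theta$ is Hermitian, and let $\chi_s$, $s\in\mathbb R$, be the characters giving the coideals with parameter. Then $(\mathrm{Rep}\,\mathcal B,\chi_s)\simeq(\mathrm{KZ}(t),X_{\lambda(s)})$, where $s\mapsto\lambda(s)$ is an affine bijection onto the unitary characters of $\mathfrak k_t$.

Theorems B and C give the conjectured equivalences. On the coideal side we treat the module category generated by the trivial module, for every value of the parameter. We do not classify other coideal modules or compute the two coefficients of the affine map. The last sentence of Theorem A shows that the K-matrix generates the quantum symmetric space in every type, including the five left open in [DM].

**Method.** The starting idea is from Salmasian, Savage and Shen [SSS]. They present the module category of the pair $(\mathfrak{gl},\mathfrak{osp})$ by adjoining to the ambient skein category a *toggle*, a morphism satisfying a twisted reflection equation. Cups and caps then bend every morphism into one with trivial target.

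We use the same presentation in every type. Unitarity replaces the explicit relations: the values of closed toggle diagrams determine all relations. Positivity of a spectral measure then determines which values occur. The commuting elements $a_\varpi$, the Harish-Chandra formula and the use of the invariant state follow ideas of [DM, DC]; we prove what we need about them.

## 2. Preliminaries

Reversing the braiding of $\mathcal C$ and inverting the braid replaces $q$ by $q^{-1}$. **We therefore assume $q>1$.**

### 2.1 The category $\mathcal C$

We use the conventions of [DM]. For $\varpi\in P_+$, let $V_\varpi$ be the simple module with unit highest vector $v_\varpi$ of weight $\varpi$. Let $V^-_\varpi$ be the simple module with unit lowest vector $u_\varpi$ of weight $-\varpi$. We call $\varpi$ *deep* when all $(\varpi,\alpha_i)$ are sufficiently large. The following facts are standard.

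**(R1)** On weight vectors,
$$\beta_{U,V}(u\otimes v)=q^{-(\mathrm{wt}\,u,\mathrm{wt}\,v)}\,v\otimes u+\cdots.$$
The other terms raise $u$ and lower $v$, and the term of degree $\alpha_i$ is a nonzero multiple of $F_iv\otimes E_iu$. Also $\beta_{U,V}^*=\beta_{V,U}$ and $\beta_{V,U}\beta_{U,V}=\vartheta_{U\otimes V}(\vartheta_U\otimes\vartheta_V)^{-1}$, where $\vartheta$ acts on $V_\varpi$ and $V_\varpi^-$ by $\vartheta_\varpi=q^{-(\varpi,\varpi+2\rho)}$.

**(R2)** Let $v'\in V$ have weight $\gamma$. For deep $\varpi$ there are intertwiners $f:V\otimes V_\varpi\to V_{\varpi+\gamma}$ and $f':V_\varpi^-\otimes V\to V^-_{\varpi-\gamma}$ with
$$\langle v_{\varpi+\gamma},f(v\otimes v_\varpi)\rangle=\langle v',v\rangle=\langle u_{\varpi-\gamma},f'(u_\varpi\otimes v)\rangle\quad\text{for all } v.$$

**(R3)** A lowest vector tensored with a highest vector is cyclic in a tensor product of two simple modules.

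Closing a right-hand strand $V$ with a cup and a cap gives the partial trace $\mathrm{tr}_V$. It is nonzero on nonzero positive morphisms. On vector spaces it is $S\mapsto(\mathrm{id}\otimes\mathrm{Tr})(S(1\otimes K_{-2\rho}))$.

### 2.2 Braids and diagrams

Module categories are semisimple with finite-dimensional morphism spaces, and we suppress associators. Let $V^\tau$ be $V$ with the action twisted by $\tau$. A *ribbon $\tau$-braid* [DNTY1] is a natural isomorphism $\eta_{X,V}:X\odot V^\tau\to X\odot V$, not assumed unitary, such that
$$\eta_{X\odot U,V}=\beta_{V,U}\,\eta_{X,V}\,\beta_{U,V^\tau},\qquad \eta_{X,U\otimes V}=\eta_{X\odot U,V}\,\eta_{X,U}.\tag{1}$$
Identity factors are omitted here and below.

Fix a simple object $m$. We call $\eta_{m,V}$ a *toggle*. A *diagram at $m$* is a linear combination of composites of morphisms $\eta_{m,V}\odot 1_U$ and $1_m\odot f$, with $f$ in $\mathcal C$. A formal diagram can be evaluated in any pointed category.

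We use Tannaka–Krein duality [DY] in the following form.

**(TK)** There are a unital C\*-algebra $A$ with a faithful state $\varphi$, and injective linear maps
$$\pi:\mathrm{Hom}(m\odot U,m\odot V)\to A\otimes\mathrm{Hom}_{\mathbb C}(U,V).$$
They preserve identities, composition and adjoints, and satisfy $\pi(S\odot f)=\pi(S)\otimes f$. Every $(\varphi\otimes\mathrm{id})\pi(S)$ is a morphism of $\mathcal C$.

Here $A$ is the reduced quantum homogeneous space of $(\mathcal M,m)$, and $\varphi$ is its invariant state. We note one consequence.

**(TK′)** If $S:m\odot V\to m$ and $\pi(S)(1\otimes v)=0$ for a cyclic vector $v$, then $S=0$.

Indeed, the intertwiner $(\varphi\otimes\mathrm{id})\pi(S^*S)$ kills $v$, so it is zero, and $\varphi$ is faithful.

### 2.3 Twining characters and bubbles

Assume $\tau^2=1$. Put $\bar\gamma=(\gamma+\tau\gamma)/2$, $\mathfrak a=\Lambda\otimes\mathbb R$ and $\Lambda_+=\Lambda\cap P_+$. The image $\bar Q_+$ of $Q_+$ is the free monoid on the distinct $\bar\alpha_i$.

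For $\varpi\in\Lambda_+$, let $\tau_\varpi:V_\varpi\to V_\varpi^\tau$ be the intertwiner fixing $v_\varpi$. Define
$$\mathrm{ch}_\varpi=\sum_{\gamma\in\Lambda}\mathrm{Tr}\big(\tau_\varpi|V_\varpi[\gamma]\big)\,e^\gamma .$$
These traces do not depend on $q$.

By Jantzen's theorem [Ja], the $\mathrm{ch}_\varpi$ are the Weyl characters of a root system $\Sigma\subset\mathfrak a$. It has weight lattice $\Lambda$, Weyl group $W$ and the same $\rho$. Its simple roots are $\alpha_i$, $\alpha_i+\alpha_{\tau i}$ or $2(\alpha_i+\alpha_{\tau i})$, according as $\tau i$ is equal to, orthogonal to, or adjacent to $i$. In particular $\tau_\varpi$ fixes the lowest vector, and the $\mathrm{ch}_\varpi$ separate the $W$-orbits in $\mathrm{Hom}(\Lambda,\mathbb C^\times)$.

The *bubble*
$$O_\varpi(X)=\vartheta_\varpi^{-1}\,\mathrm{tr}_{V_\varpi}(\eta_{X,V_\varpi}\tau_\varpi)\in\mathrm{End}(X)$$
is natural in $X$. By (1), $O_\varpi(m\odot U)$ is a diagram at $m$.

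**Lemma 1.** Let $t\in T_\tau$ and $\varepsilon=t|_\Lambda$. Up to positive multiples, the roots of $\mathfrak k_t$ are the $\alpha\in\Sigma$ with $\varepsilon(\alpha)=1$. Each root of $\mathfrak k_t$ is $W$-conjugate to some $\bar\alpha_i$. The Weyl group of $\mathfrak k_t$ is the stabilizer $W_\varepsilon$.

*Proof.* Roots of $\mathfrak k_t$ are projections of roots of $\mathfrak g$, so they lie on rays through elements of $\Sigma$. Elements of $W$ have $\tau$-fixed representatives in $G$, so it suffices to examine the ray through $\bar\alpha_i$.

If $\tau i=i$, then $\sigma_tE_i=\varepsilon(\alpha_i)E_i$, which gives the claim on this ray. If $\tau i\ne i$, then $\varepsilon(\alpha_i+\alpha_{\tau i})=1$, and $E_i+\sigma_tE_i$ is a fixed vector of weight $\bar\alpha_i$. There is no other root on the ray, since the root system of $\mathfrak k_t$ is reduced.

Finally, $W_\varepsilon$ is generated by the reflections in the roots with $\varepsilon(\alpha)=1$, because $\Lambda$ is the full weight lattice of $\Sigma$ [St]. ∎

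Call $(\varepsilon,\xi)$ *admissible* if $\varepsilon=t|_\Lambda$ with $t\in T_\tau$, and $\xi\in\mathfrak a$ satisfies $(\xi,\kappa^\vee)\in\mathbb Z\setminus\{0\}$ for all roots $\kappa$ of $\mathfrak k_t$. Call it *$\mathfrak k$-dominant* if $(\xi,\kappa)>0$ for all positive $\kappa$. The admissible $\mathfrak k$-dominant pairs are exactly the pairs $(t|_\Lambda,\lambda+\rho_t)$.

## 3. The braid is self-adjoint up to the centre

**Lemma 2.** For any ribbon $\tau$-braid on $(\mathcal M,m)$ we have $\tau^2=1$. There is a character $z$ of $P/Q$ such that $\eta_{X,V}^*=z(V)\,\eta_{X,V^\tau}$ for simple $V$, where $z(V)$ is the value of $z$ on any weight of $V$.

*Proof.* We first prove a claim. Let $f_X:X\odot V\to X\odot V'$ be natural in $X$ and satisfy $f_{m\odot U}=\beta_{U,V'}^{-1}f_m\beta_{U,V}$. Then $f_m$ comes from a morphism of $\mathcal C$.

Bending the strand $V'$ down reduces the claim to the case $V'=\mathbb 1$. We may then take $V=V_\varpi^-$, and must show $f_m=0$ when $\varpi\ne0$. Put $x=\pi(f_m)(1\otimes u_\varpi)\in A$. Naturality with respect to $f_m^*$ says
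$$f_{m\odot V}(f_m^*\odot 1)=f_m^*f_m.$$
By (R1), its $(u_\varpi,u_\varpi)$ entry is $q^{-|\varpi|^2}xx^*=x^*x$. Taking norms gives $x=0$, so $f_m=0$ by (TK′).

Since $\beta^*=\beta$, the family $\eta^\dagger_{X,V}=(\eta_{X,V^{\tau^{-1}}})^*$ is a ribbon $\tau^{-1}$-braid. By (1), the claim applies to $\eta^{-1}\eta^\dagger$. Hence $V^{\tau^{-1}}\cong V^\tau$ for all $V$, so $\tau^2=1$. Moreover $\eta^\dagger$ and $\eta$ differ by a scalar on each simple $V$. By (1) these scalars are multiplicative under tensor products, so they form a character of $P/Q$. ∎

From now on $\tau^2=1$.

## 4. The Vogan category

A *toggle module* is a pre-Hilbert space $H$ with invertible maps $Z_V:H\otimes V^\tau\to H\otimes V$, natural in $V$, such that
$$Z_{U\otimes V}=\beta_{V,U}Z_V\beta_{U,V^\tau}Z_U,\qquad Z_V^*=z(V)Z_{V^\tau}\tag{2}$$
for a character $z$ of $P/Q$. These are \*-representations of the twisted reflection equation algebra. By Lemma 2, every representation of $A$ is a toggle module, with $Z_V=\pi(\eta_{m,V})$.

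The *entries* are the operators $Z_{v',v}=\langle v'|Z_V|v\rangle$ on $H$. Morphisms are linear maps commuting with all entries. The braid relations show that $H\otimes U$ is a toggle module with operators $\beta_{V,U}Z_V\beta_{U,V^\tau}$. Naturality with respect to $\beta$ shows that $Z_U:H\otimes U^\tau\to H\otimes U$ is a morphism.

A product of two entries is a linear combination of entries, with coefficients independent of $H$. Indeed, by (2) and (R1), the entries of $\beta_{V,U}^{-1}Z_{U\otimes V}$ are obtained from the products $Z_{v',v}Z_{u',u}$ by an invertible triangular matrix.

Put $b_\varpi=Z_{u_\varpi,u_\varpi}$. By (R1), $b_\varpi$ acts on $H\otimes U$ as $b_\varpi\otimes K_{\varpi+\tau\varpi}$. Hence
$$\langle u_\varpi|Z_{U\otimes V^-_\varpi}|u_\varpi\rangle=(b_\varpi\otimes K_{\varpi+\tau\varpi})Z_U=Z_U(b_\varpi\otimes K_{\varpi+\tau\varpi}).\tag{3}$$
Set $a_\varpi=q^{|\bar\varpi|^2+4(\varpi,\rho)}b_\varpi$. From (2) and (3),
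$$a_\varpi a_{\varpi'}=a_{\varpi+\varpi'},\qquad a_\varpi^*=z(-\varpi)a_{\tau\varpi},\qquad a_\varpi Z_{v',v}=q^{2(\bar\varpi,\,\mathrm{wt}\,v-\mathrm{wt}\,v')}Z_{v',v}\,a_\varpi.\tag{4}$$

A nonzero vector $h$ has *phase* $t\in T$ and *weight* $\xi\in\mathfrak a$ if $a_\varpi h=t(-\varpi)q^{2(\varpi,\xi)}h$ for all $\varpi$. By (4), every joint eigenvector with nonzero eigenvalues has this form, and
$$z(-\varpi)=t(\varpi+\tau\varpi).\tag{5}$$
In particular $t\in T_\tau$.

For a weight vector $u\perp u_\varpi$ in $V^-_\varpi$, call $Z_{u_\varpi,u}$ a *raising operator* and $Z_{u,u_\varpi}$ a *lowering operator*. They preserve the phase, and respectively add and subtract a nonzero element of $\bar Q_+$ from the weight. Taking adjoints exchanges the two kinds. A weight vector killed by all raising operators is *primitive*.

**Lemma 3.** Let $\Omega$ be a primitive unit vector of phase $t$ and weight $\xi$, and let $L$ be the submodule it generates.

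(a) $L$ is spanned by products of lowering operators applied to $\Omega$. Its weight spaces are finite-dimensional, and its only primitive vectors are the multiples of $\Omega$.

(b) For simple $V$ and $v'\in V$ of weight $\gamma$,
$$\langle\Omega,Z_{v',v}\Omega\rangle=\vartheta_V\,t(\gamma)\,q^{-2(\gamma,\xi-\rho)+|\gamma|^2-|\bar\gamma|^2}\langle v',v\rangle .$$

(c) $L$ is determined by $(t,\xi)$ up to unitary isomorphism, and $O_\varpi(L)=\mathrm{ch}_\varpi(t\,q^{-2\xi})$.

*Proof.* Take $f'$ from (R2), and put $Y=V_\varpi^-$ and $f=f'\beta_{Y,V}^{-1}$. By (2) and naturality,
$$Z_{V^-_{\varpi-\gamma}}f=f'Z_Y\beta_{V,Y^\tau}Z_V.$$
Take the entry between $u_{\varpi-\gamma}$ and $v\otimes u_\varpi$, where $v$ is a weight vector:
$$Z_{u_{\varpi-\gamma},\,f(v\otimes u_\varpi)}=q^{(\tau\varpi,\gamma)}\,b_\varpi Z_{v',v}+\sum_{\mathrm{wt}\,v''<\gamma}(\text{lowering operator})\,Z_{v'',v}.\tag{6}$$
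If $\mathrm{wt}\,v\ne\gamma$, the left side is a raising operator or zero. Otherwise, by (R1), it equals
$$q^{(\varpi,\gamma)}\vartheta_V\vartheta_\varpi\vartheta_{\varpi-\gamma}^{-1}\langle v',v\rangle\, b_{\varpi-\gamma}.$$

Apply (6) to $\Omega$. Induction on $\gamma$ gives the spanning statement in (a). A primitive vector orthogonal to $\Omega$ is therefore orthogonal to all of $L$, so only multiples of $\Omega$ are primitive.

Fix a weight vector $h$ and $\mu\in Q_+$. By (3), the spaces $\{Z_{u,u_\varpi}h:u\in V^-_\varpi[\mu-\varpi]\}$ increase with $\varpi$. Their dimensions are bounded by Kostant's partition function at $\mu$. So weight spaces are finite-dimensional.

For (b), take the expectation of (6) in $\Omega$. The sum contributes zero. Substituting
$$b_\varpi\Omega=t(-\varpi)q^{2(\varpi,\xi)-|\bar\varpi|^2-4(\varpi,\rho)}\Omega$$
gives the formula.

For (c), the inner products of the vectors $Z_{v',v}\Omega$ are determined by (b), (5) and the product rule for entries. The bubble formula follows from (b), since only weights $\gamma=\bar\gamma$ contribute to the trace. ∎

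We write $L(t,\xi)$ for this module, when it exists. Let $\mathcal V(t)$ be the category of finite orthogonal sums of such modules of phase $t$.

**Lemma 4.** Let $L=L(t,\xi)$. Then $L\otimes U$ is a finite orthogonal sum of modules $L(t,\xi+\bar\gamma)$, with $\gamma$ a weight of $U$. Every primitive vector of $L\otimes U$ has a nonzero component in $\Omega\otimes U$. Thus $\mathcal V(t)$ is a ribbon $\tau$-braided module C\*-category, with braid $Z$.

*Proof.* By (R1), a raising operator $e$ acts on $L\otimes U$ as $e\otimes(\text{invertible diagonal operator})$ plus terms that raise the weight in $U$. Write a primitive vector as $\sum h_j\otimes u_j$ in a weight basis of $U$. Choose $u_j$ of minimal weight with $h_j\neq0$. Then $h_j$ is primitive, hence a multiple of $\Omega$.

So the primitive vectors have the stated weights and span a finite-dimensional space. An orthonormal basis of them generates mutually orthogonal submodules. The orthogonal complement of their sum is a submodule whose weights are bounded above and which has no primitive vector, so it is zero. Since weight spaces are finite-dimensional, the sum is all of $L\otimes U$. ∎

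The vector $\Omega\otimes v_\varpi$ spans the top weight space of $L\otimes V_\varpi$. It generates the *Cartan summand* $L(t,\xi+\bar\varpi)$, which has multiplicity one. By Lemma 3(b),
$$Z_{V_\varpi}(\Omega\otimes v_\varpi)=t(\varpi)\,q^{|\xi|^2-|\xi+\bar\varpi|^2}\,\Omega\otimes v_\varpi.\tag{7}$$

**Comparison with the twisted double.** In [DNTY1] the Vogan picture is phrased through a $\nu$-twisted double, $\nu=\sigma_t$. It is generated by the $F_i$, their adjoints and a Cartan part. Up to Cartan factors, its braid is $\mathcal R_{21}(\mathrm{id}\otimes\nu)(\mathcal R)(1\otimes\vartheta)$.

Triangularity of $\mathcal R$ shows that $a_\varpi$ is a Cartan element and that raising operators kill highest weight vectors. It also shows that $F_i$ is a lowering operator, up to an invertible Cartan factor. So an irreducible highest weight module of the double is generated under the entries by a primitive vector. The proof of Lemma 3(b) does not use positivity of the form. Hence the contravariant form is positive exactly when $L(t,\xi)$ exists, and the unitary highest weight modules of the double form the category $\mathcal V(t)$.

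## 5. Which bubble values occur

**Proposition 5.** For every $(\mathcal M,m)$ there is a unique $W$-orbit of pairs $(\varepsilon,\xi)\in\mathrm{Hom}(\Lambda,U(1))\times\mathfrak a$ with
$$O_\varpi(m)=\mathrm{ch}_\varpi(\varepsilon q^{-2\xi})\quad\text{for all }\varpi\in\Lambda_+ .$$
These pairs are admissible. For each $\mathfrak k$-dominant pair in the orbit and each $t$ with $t|_\Lambda=\varepsilon$, the module $L(t,\xi)$ exists.

We call this orbit the *invariant* of $m$.

*Proof.* **Step 1: a primitive vector.** We have $a_\rho\ne0$ in $A$. Otherwise, bend the toggle on $V=V_\rho^-$ into a morphism $m\odot(V^\tau\otimes\bar V)\to m$. This morphism would vanish by (R3) and (TK′), although the toggle is invertible.

Choose a character of the commutative C\*-algebra generated by the $a_\varpi$ at which $|a_\rho|$ is maximal. It is nonzero on every $a_\varpi$, since $\rho$ is the sum of the fundamental weights. Extend it to a state of $A$. The GNS vector is a weight vector, of some phase $t$ and weight $\xi$. It is primitive, because raising operators increase $|a_\rho|$.

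Lemma 3(c) now gives the formula for $O_\varpi(m)$, with $\varepsilon=t|_\Lambda$. The orbit is unique because the $\mathrm{ch}_\varpi$ separate orbits.

**Step 2: moments.** Put $y=\varepsilon^{-1}q^{2\xi}$. For $\varpi\in\Lambda_+$, the intertwiner $(\varphi\otimes\mathrm{id})(Z_{V_\varpi}\tau_\varpi)$ is the scalar $\vartheta_\varpi O_\varpi(m)/\dim_qV_\varpi$. Apply this to $V^-_\varpi$ and use the product formula for $\dim_q$:
$$\varphi(a_\varpi)=c\;\mathrm{ch}_\varpi(y)\prod_{\alpha>0}\big(1-q^{-2(\varpi+\rho,\alpha)}\big)^{-1}.\tag{8}$$
Here $c>0$ is a constant, and the product is over the positive roots of $\mathfrak g$.

**Step 3: regularity.** By Step 1, $|\varphi(a_{n\rho})|\le\|a_\rho\|^n=|y(\rho)|^n$. The Weyl denominator formula gives
$$\mathrm{ch}_{n\rho}(y)=y(\rho)^n\prod_{\alpha\in\Sigma_+}\big(1+y(-\alpha)+\dots+y(-\alpha)^n\big).$$
By (8), this product over $\Sigma_+$ is bounded in $n$. Each $y(-\alpha)$ is real, since $\varepsilon(\alpha)^2=1$. For even $n$, every factor is therefore at least $1/2$. Hence $y(\alpha)\neq1$ for all $\alpha\in\Sigma$. By Lemma 1, $\xi$ is regular for $\mathfrak k_t$.

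**Step 4: the spectral measure.** Define $p$ by $\prod_{\alpha>0}(1-e^{-\bar\alpha})^{-1}=\sum_\mu p(\mu)e^{-\mu}$. It is supported on $\bar Q_+$, and $p(0)=1$. By Step 3 we may insert Weyl's character formula into (8). This gives $\varphi(a_\varpi)=\int x(\varpi)\,d\omega(x)$ for the finite complex measure
$$\omega=c'\sum_{w\in W}\sum_{\mu\in\bar Q_+}\mathrm{sgn}(w)\,p(\mu)\,x_{w,\mu}(\rho)\,\delta_{x_{w,\mu}},\qquad x_{w,\mu}=(wy)\,q^{-2\mu},\quad c'\ne0 .$$

Compare $\omega$ with the joint spectral measure of $(a_\varpi)_{\varpi\in\Lambda_+}$ in the state $\varphi$. By (4) and (5), both are compactly supported in the set of multiplicative $x:\Lambda_+\to\mathbb C$ with $\overline{x(\varpi)}=z(-\varpi)x(\varpi)$. By Stone–Weierstrass they are equal. So $\omega\geq0$. Since $\varphi$ is faithful, the support of $\omega$ is the joint spectrum. Its atoms accumulate only where $x(\rho)=0$.

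Now let $(\varepsilon,\xi)$ be any $\mathfrak k$-dominant pair in the orbit. The mass of $\omega$ at $\varepsilon^{-1}q^{2\xi'}$ is a nonzero constant times $q^{2(\rho,\xi')}N(\xi')$, where
$$N(\xi')=\sum_{w\in W_\varepsilon}\mathrm{sgn}(w)\,p(w\xi-\xi').$$
Each $\xi-w\xi$ lies in the cone spanned by the $\bar\alpha_i$, and it is nonzero for $w\ne1$. Therefore
$$N(\xi)=1,\qquad N(\xi+\mu)=0\ \ (0\neq\mu\in\bar Q_+),\qquad N\ge0 .\tag{9}$$

**Step 5: integrality.** Let $\kappa$ be a simple root of the corresponding $\mathfrak k_t$, with reflection $s$. The $\mathfrak k$-chamber of $\xi$ contains a $\Sigma$-chamber having $\kappa^\perp$ as a wall. Moving that chamber to the dominant one by $W$, we may assume $\kappa=\bar\alpha_i$, with the pair still $\mathfrak k$-dominant.

The term $w=s$ contributes $-1$ to $N(s\xi)\ge0$. So $w\xi-s\xi\in\bar Q_+$ for some $w\ne s$ in $W_\varepsilon$. The sum
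$$(\xi-w\xi)+(w\xi-s\xi)=(\xi,\kappa^\vee)\kappa$$
lies on an extremal ray of the cone, so both terms do. Since $|w\xi|=|\xi|$, this forces $w=1$. Thus $(\xi,\kappa^\vee)\bar\alpha_i\in\bar Q_+$, and $(\xi,\kappa^\vee)$ is an integer. This proves admissibility.

**Step 6: existence.** By (9), $\varepsilon^{-1}q^{2\xi}$ lies in the joint spectrum, while $\varepsilon^{-1}q^{2(\xi+\mu)}$ does not for $0\ne\mu\in\bar Q_+$. Extend this point to a character of the algebra generated by all $a_\varpi$, and then to a state of $A$. The GNS vector is primitive of weight $\xi$, and its phase restricts to $\varepsilon$.

For $t_1\in T$, replacing $Z_V$ by $t_1Z_V\tau(t_1)^{-1}$ preserves (2) and multiplies the phase by $t_1\tau(t_1)^{-1}$. These elements exhaust the annihilator of $\Lambda$, so every extension $t$ of $\varepsilon$ occurs. ∎

In particular, whenever $L(t,\xi)$ exists, the pair $(t|_\Lambda,\xi)$ is admissible.

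## 6. Bubbles determine the category

**Proposition 6.** Suppose $(\mathcal M,m)$ and $(\mathcal M',m')$ have the same invariant. Then a formal diagram vanishes at $m$ if and only if it vanishes at $m'$. If all morphisms between the objects $m\odot V$ are diagrams, there is a faithful braid-preserving module \*-functor $F:(\mathcal M,m)\to(\mathcal M',m')$ with $F(m)=m'$.

*Proof.* By (5), both categories have the same $z$. For a formal diagram $D$, the matrix coefficients of $\pi(D)^*\pi(D)$ are therefore the same linear combinations of entries in both categories.

The value of $\varphi$ on an entry is determined by the bubbles. Indeed, $(\varphi\otimes\mathrm{id})(Z_{V_\varpi})$ is zero unless $\tau\varpi=\varpi$, and in that case it was computed in Step 2. So $(\varphi\otimes\mathrm{id})(\pi(D)^*\pi(D))$ is the same in both categories. It vanishes exactly when $D$ does.

Define $F$ by sending each diagram at $m$ to the same diagram at $m'$, and extend to summands. ∎

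Call a simple object of $\mathcal V(t)$ *isolated* if no non-isomorphic simple object of $\mathcal V(t)$ has the same invariant.

**Lemma 7.** If $L(t,\xi)$ exists, then $L(t,\xi+\bar\varpi)$ is isolated for all deep $\varpi$.

*Proof.* We first show that there is a constant $C$ such that every existing $L(t,\xi')$ satisfies
$$(\xi',\alpha_i)\ge-C\qquad\text{whenever }\tau i\ne i.\tag{10}$$

For the fundamental weight $\varpi_i$, write $u_i=u_{\varpi_i}$ and $b_i=b_{\varpi_i}$. Let $u_i'$ be a unit multiple of $E_iu_i$, and put $e_i=Z_{u_i,u_i'}$ and $f_i=Z_{u_i',u_i}$. By (R1), $e_j$ acts on $H\otimes U$ as
$$e_j\otimes D+b_j\otimes D'E_{\tau j},$$
where $D,D'$ are invertible diagonal operators independent of $H$.

The morphism $Z_U$ commutes with $e_j$. Take $U=V^-_{\varpi_i}$ and the matrix coefficient between $\Omega\otimes u_i'$ and $\Omega\otimes u_i$. Writing $b_j$ also for its eigenvalue on $\Omega$, we get
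$$\langle\Omega,e_jf_i\Omega\rangle=b_j\big(\delta_{ij}\,c_1\langle\Omega,Z_{u_i',u_i'}\Omega\rangle+\delta_{i,\tau j}\,c_2\,b_i\big),$$
with $c_1,c_2\neq0$ independent of $\xi'$.

Now $e_j^*$ is a unimodular multiple of $f_{\tau j}$, and $|b_i|=|b_{\tau i}|$. Let $\tau i\ne i$. Then $\|f_i\Omega\|^2$ and $\|f_{\tau i}\Omega\|^2$ are constant multiples of $|b_i|^2$. By Lemma 3(b), $|\langle f_{\tau i}\Omega,f_i\Omega\rangle|$ is a nonzero constant multiple of $|b_i|^2q^{-2(\alpha_i,\xi')}$. Cauchy–Schwarz gives (10).

Suppose now that $L(t,\xi')$ exists, where $\xi'=w(\xi+\bar\varpi)$ and $1\ne w\in W_\varepsilon$. Then $(\xi',\kappa^\vee)=-n$ for some positive root $\kappa$ of $\mathfrak k_t$, where $n$ is a large integer. By Lemma 1, $\kappa$ is conjugate to some $\bar\alpha_i$.

- If $i$ and $\tau i$ are adjacent, then $\kappa$ belongs to a component of type $A_{2r}$ with no $\tau$-fixed node. This contradicts (10).
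- Otherwise $(P,\kappa^\vee)=\mathbb Z$, so the monoid $(P_+,\kappa^\vee)$ contains all large integers. Choose $\varpi'\in P_+$ with $(\varpi',\kappa^\vee)=n$. The Cartan summand $L(t,\xi'+\bar\varpi')$ exists, and its weight is orthogonal to $\kappa$. This contradicts admissibility. ∎

**Proposition 8.** Let $L=L(t,\xi)$. Every morphism $L\otimes U\to L\otimes V$ is a diagram at $L$.

*Proof.* By bending strands, it suffices to treat $\mathrm{Hom}(L\otimes V,L)$. Composition pairs this space perfectly with $\mathrm{Hom}(L,L\otimes V)$. So, given $\psi:L\to L\otimes V$ nonzero, we need a diagram $D$ with $D\psi\ne0$.

By Lemma 4, $\psi\Omega=\Omega\otimes v_0+\cdots$ with $v_0\ne0$. Let $v'$ be a nonzero weight component of $v_0$, of weight $\gamma$. Then $\bar\gamma=0$. Since $\tau$ permutes the fundamental weights, we can write $\gamma=\tau\varpi-\varpi$ with $\varpi$ as deep as we wish.

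Put $Y=V_\varpi$, so that $Y^\tau\cong V_{\varpi+\gamma}$. Take $f:V\otimes Y\to Y^\tau$ from (R2), and set
$$S=Z_Y(1\otimes f)(\psi\otimes1)\in\mathrm{End}(L\otimes Y).$$
By (R2) and (7), $S$ multiplies $\Omega\otimes v_\varpi$ by a scalar $c\ne0$.

Let $\Pi$ be the projection onto the Cartan summand, so $\Pi S=c\,\Pi$. By Lemma 7, $\Pi$ is a polynomial in the bubbles of $L\otimes Y$, hence a diagram. Therefore $D=\mathrm{tr}_Y(\Pi Z_Y(1\otimes f))$ is a diagram, and $D\psi=c\,\mathrm{tr}_Y(\Pi)\ne0$. ∎

**Proposition 9.** Every simple object of $\mathcal V(t)$ is isolated.

*Proof.* Let $L=L(t,\xi)$ and $L'=L(t,\xi')$ have the same invariant. Then $\xi'\in W_\varepsilon\xi\subset\xi+\bar Q$ by admissibility. So $\xi+\bar\varpi=\xi'+\bar\varpi'$ for some deep $\varpi,\varpi'$. Thus $L$, $L'$ and the isolated object $L''=L(t,\xi+\bar\varpi)$ generate the same module category.

By Propositions 6 and 8, this category has a braid-preserving module autoequivalence $F$ with $F(L)=L'$. It preserves invariants, so $F(L'')\cong L''$. Under the resulting identification $F(L''\otimes V)\cong L''\otimes V$, it fixes every diagram at $L''$. By Proposition 8 it fixes every projection in $\mathrm{End}(L''\otimes V)$. Hence $L'=F(L)\cong L$. ∎

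**Proposition 10.** If $m$ has the same invariant as $L=L(t,\xi)$, then $(\mathcal M,m)\simeq(\mathcal V(t),L)$.

*Proof.* Propositions 6 and 8 give a faithful functor $F:(\mathcal V(t),L)\to(\mathcal M,m)$. For simple $L'\not\cong L$, the bubbles act on $F(L')$ by the same scalars as on $L'$. By Proposition 9, $F(L')$ therefore does not contain $m$.

So the multiplicity of $m$ in $m\odot V=F(L\otimes V)$ equals that of $L$ in $L\otimes V$. By bending strands, all corresponding morphism spaces have equal dimension. Thus $F$ is full, and hence an equivalence. ∎

By Propositions 5, 8 and 10, the invariant is complete, and in every pointed category all morphisms $m\odot U\to m\odot V$ are diagrams.

## 7. The KZ categories

We recall the construction of [En, DNTY1]. The objects of $\mathrm{KZ}(t)$ are the finite-dimensional unitary representations of $\mathfrak k_t$. The Drinfeld category acts by $X\odot V=X\otimes V$, with a unitary associator given by the monodromy of the 2-cyclotomic KZ equation. Written as a $\tau$-braid, the braid is
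$$\eta_{X,V}=q^{-(C_{X\otimes V}-C_X)}(1\otimes t),\tag{11}$$
where $C$ is the Casimir element of $\mathfrak k_t$.

The construction is compatible with conjugation. In particular, a $\tau$-fixed representative of $w\in W$ identifies $\mathrm{KZ}(t)$ with $\mathrm{KZ}(wt)$.

We transport $\mathrm{KZ}(t)$ to $\mathcal C$ by the unitary braided equivalence of [NT1]. A braided autoequivalence of $\mathcal C$ fixing all isomorphism classes is monoidally trivial [NT2]. So the equivalence commutes with $\tau$ up to a unitary monoidal isomorphism, which is unique up to the centre of $G$.

**Proposition 11.** For a suitable choice of this isomorphism, $X_\lambda\in\mathrm{KZ}(t)$ has invariant $(t|_\Lambda,\lambda+\rho_t)$ for all $t$ and $\lambda$.

*Proof.* The classical intertwiner $\tau_\varpi$ is transported to $\delta(\varpi)^{-1}\tau_\varpi$ for some scalar $\delta(\varpi)$. In both categories, the traces of $\tau$ on tensor product multiplicity spaces are the structure constants of the $\mathrm{ch}_\varpi$. So $\delta(\varpi'')=\delta(\varpi)\delta(\varpi')$ whenever $\mathrm{ch}_{\varpi''}$ occurs in $\mathrm{ch}_\varpi\mathrm{ch}_{\varpi'}$. Thus $\delta$ is a character of $\Lambda/\mathbb Z\Sigma$, and it is $W$-invariant.

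Call $\zeta_Y=\mu+\rho_t$ the *parameter* of $Y=X_\mu$. Put $X=X_\lambda$ and $\zeta=\zeta_X$. Conjugating by $W$, assume that $\zeta$ is dominant for $\mathfrak g$. Represent the invariant of $X$ by $(\varepsilon,\xi)$ with $\xi$ dominant for $\mathfrak g$. Propositions 5 and 10 give an equivalence $Y\mapsto L(t',\xi_Y)$, where $t'|_\Lambda=\varepsilon$ and $\xi_X=\xi$.

*The weight.* By (11), on the $Y'$-isotypic part of $Y\odot V$ the braid is $q^{|\zeta_Y|^2-|\zeta_{Y'}|^2}$ times a unitary. Comparing with (7), we see that $|\zeta_Y|^2-|\xi_Y|^2$ is unchanged on passing to a Cartan summand in $\mathcal V(t')$. Any two simple objects of the pointed category have a common Cartan summand, so this difference is constant.

For $\varpi\in\Lambda_+$, let $Y$ run over the summands of $X\odot V_\varpi$. Both $\zeta_Y-\zeta$ and $\xi_Y-\xi$ are projections of weights of $V_\varpi$, and each takes the value $\varpi$. Hence
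$$|\varpi|^2+2(\varpi,\zeta)=\max_Y\big(|\zeta_Y|^2-|\zeta|^2\big)=\max_Y\big(|\xi_Y|^2-|\xi|^2\big)=|\varpi|^2+2(\varpi,\xi).$$
So $\xi=\zeta$.

*The phase.* Let $X'\subset X\odot V_\rho$ correspond to $L(t',\xi+\rho)$. It attains the maximum above. So its parameter is $\zeta+\bar\gamma$ with $|\bar\gamma|=|\rho|$ and $(\gamma,\zeta)=(\rho,\zeta)$. This forces $\gamma=w\rho$ with $w\in W$ and $w\zeta=\zeta$. Conjugating by $w^{-1}$, we may assume that $X'$ has the strictly dominant parameter $\zeta+\rho$.

Then $X'\odot V_\varpi$ has a unique summand whose parameter has maximal norm. It is generated by the tensor product of the highest vectors. On this summand, the eigenvalue of $\eta\tau_\varpi$ has phase $\delta(\varpi)t(\varpi)$ by (11), and phase $\varepsilon(\varpi)$ by (7). So $\varepsilon=\delta\,t|_\Lambda$.

Both $\varepsilon$ and $t$ are trivial on each $\alpha_i+\alpha_{\tau i}$, and $\delta$ is trivial on $\Sigma$. Hence $\delta$ is trivial on $\Lambda\cap Q$ and extends to a character of $P/Q$. Changing the isomorphism by this central element makes $\delta=1$. ∎

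**Proof of Theorem A.** Lemma 2 gives $\tau^2=1$. The invariant is admissible by Proposition 5 and complete by §6. Every admissible orbit is realized by some $(\mathrm{KZ}(t),X_\lambda)$, by Proposition 11. Generation by the braid was proved in §6. ∎

**Proof of Theorem B.** By Propositions 11 and 5, every $L(t,\lambda+\rho_t)$ exists. If $L(t,\xi)$ exists, then by admissibility $\xi$ is $W_\varepsilon$-conjugate to some $\lambda+\rho_t$. Proposition 9 then gives $\xi=\lambda+\rho_t$.

Proposition 10 gives an equivalence on each connected component. These equivalences preserve invariants, so they induce the stated bijection of simple objects. ∎

## 8. The Letzter–Kolb coideals

Put $\theta$ in Satake form, with action $\Theta$ on weights, and let $K=G^\theta$. The \*-algebra $\mathcal B$ is generated by the following elements:

- $E_j$ and $F_j$ for the black nodes $j$;
- $K_\mu$ for the weights $\mu$ with $\Theta\mu=\mu$;
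- $B_i=F_i+(\text{a term of weight }{-\Theta\alpha_i}>0)$ for the white nodes $i$.

Let $\mathrm{Rep}\,\mathcal B$ be its category of finite-dimensional \*-representations in which the $K_\mu$ are positive. We use three known results.

**(B1)** [BK, Ko2, DNTY1] $\mathrm{Rep}\,\mathcal B$ is a ribbon twist-braided module C\*-category. Its braid is given by elements of $\mathcal B\otimes\mathrm{End}(V)$.

**(B2)** [Le] We have $\dim V_\varpi^{\mathcal B}=\dim V_\varpi^K$ for all $\varpi$.

Letzter's theorem is for generic $q$, but it persists at our numerical $q$, as follows. The dimension of the invariants can only increase under specialization. Conversely, $V_\varpi=\mathcal Bv_\varpi$, so an invariant vector is determined by its component along $v_\varpi$. If that component is nonzero, then $\Theta\varpi=-\varpi$. Moreover, when $\Theta\alpha_i=-\alpha_i$, the operator $B_i$ must be singular on the $\alpha_i$-string through $v_\varpi$. There it is tridiagonal with zero diagonal and nonzero off-diagonal entries, so $(\varpi,\alpha_i^\vee)$ is even. These are the Cartan–Helgason conditions.

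**(B3)** [DNTY1, Appendix C; Ko1] Let $G$ be simple and $\theta$ Hermitian. By the defining relations of $\mathcal B$, its one-dimensional objects form a family $\chi_s$, $s\in\mathbb R$ (see [Sch] for all characters). The \*-coideals with parameter are $(\chi_s\otimes\mathrm{id})\Delta(\mathcal B)$.

On generators, $\chi_s$ differs from the counit in one of two ways. Either $\chi_s(B_o)=c\,(q^s-q^{-s})$ for one node $o$, or $\chi_s(K_\mu)=q^{s(\mu,\mu_0)}$ for a fixed weight $\mu_0$. The $\chi_s$ occurring in objects of $\mathcal C$ have $s\in N^{-1}\mathbb Z$ for a fixed integer $N$. This is clear in the second case. In the first, it is Koornwinder's computation of the spectrum of $B_o$ [Koo].

### Proof of Theorem C(1)

By Theorem A, $(\mathrm{Rep}\,\mathcal B,\chi_0)\simeq(\mathrm{KZ}(t),X)$ for some $t$ and some irreducible $X$. Conjugate $\sigma_t$ to a Satake form $\theta'$, with associated $\Theta'$ and $K'$. By (B2),
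$$\dim V_\varpi^K=\dim\mathrm{Hom}_{K'}(V_\varpi,\mathrm{End}\,X)\quad\text{for all }\varpi.\tag{12}$$

The spherical weights of $K$ form a monoid spanning the $(-1)$-eigenspace of $\Theta$, and likewise for $K'$. By (12), every spherical weight of $K'$ is spherical for $K$.

Conversely, let $\varpi$ be spherical for $K$. By the Iwasawa decomposition, $v_{n\varpi}$ generates $V_{n\varpi}$ under $K'$. So by (12), the $\Theta'$-fixed part of $n\varpi$ is a weight of $\mathrm{End}\,X$ for every $n$. Hence $\Theta'\varpi=-\varpi$.

Thus $\Theta=\Theta'$. The Satake diagrams agree, so $\sigma_t$ is $G$-conjugate to $\theta$. Every irreducible $K$-module occurs in some $V_\varpi$, so (12) now forces $\mathrm{End}\,X=\mathbb C$.

It remains to compare dimensions. The objects of $(\mathrm{KZ}(t),X)$ are the $X\otimes Y$ with $Y\in\mathrm{Rep}\,K$. Let $d(Y)$ be the dimension of the corresponding $\mathcal B$-module. Then $d$ is an additive functional on the representation ring $R(K)$, nonnegative on representations, with
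$$d(1)=1,\qquad d(Y\otimes V)=d(Y)\dim V\quad(V\in\mathrm{Rep}\,G).$$

We use the standard Choquet–Deny argument. Such functionals form a compact convex set. For $Y\subset V$, the functional $d(\,\cdot\otimes Y)$ is dominated by $(\dim V)\,d$, so extreme points are ring homomorphisms. A ring homomorphism is evaluation at a semisimple element $k\in K_{\mathbb C}$. The condition $\mathrm{Tr}_V(k)=\dim V$ for all $V$ forces $k=1$. By Krein–Milman, $d=\dim$. ∎

### Proof of Theorem C(2)

By (B1) and (B3), after enlarging $N$, each $O_\varpi(\chi_s)$ is a Laurent polynomial in $q^{s/N}$. Admissible pairs have trivial stabilizer in $W$. So the invariants of the $\chi_s$ lift to a real-analytic path of admissible pairs, starting from the pair found in part (1).

The possible $\varepsilon$ form a finite set, and the numbers $(\xi,\kappa^\vee)$ are integers. Both are therefore constant along the path. So the path has the form
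$$\big(t|_\Lambda,\ \rho_t+x(s)\lambda_0\big),$$
where $\lambda_0$ generates the character group of $K$ and $x$ is real-analytic. Theorem A gives the stated equivalence, with $\lambda(s)=x(s)\lambda_0$.

By part (1), for each $n\in\mathbb Z$ the character $(x(0)+n)\lambda_0$ corresponds to a one-dimensional $\mathcal B$-submodule of an object of $\mathcal C$. By (B3), $x(s_n)=x(0)+n$ for some $s_n\in N^{-1}\mathbb Z$.

Some $\mathrm{ch}_\varpi$ is nonconstant on the line above. Enlarging $N$ again, the bubble formula places the analytic curve $(q^{s/N},q^{x(s)/N})$ on an irreducible algebraic curve in $(\mathbb C^\times)^2$. That curve contains infinitely many points of a finitely generated subgroup. By Lang's theorem [La], it is a translate of a subtorus.

Hence $x$ is affine. It takes infinitely many values, so it is a bijection of $\mathbb R$. ∎
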